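\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ov}{\overline\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Breakdown for the semigeostrophic equations]{Breakdown in the Cauchy problem for the semigeostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the incompressible semigeostrophic equations in a smooth bounded convex domain of dimension two or three. In every such domain we show that smooth, uniformly convex initial data can develop a singularity in finite time, at which the Hessian of the pressure becomes unbounded. In the plane this happens whenever the variation of the wind speed along the wall is large compared with a power of the energy, and it can happen with constant potential vorticity. We also give smooth data for which every weak Lagrangian solution develops a jump discontinuity.
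\end{abstract}
\maketitle

\section{Introduction}

The semigeostrophic equations
\begin{equation}\label{eq:sg}
\partial_t\nabla P+(u\cdot\nabla)\nabla P=J(\nabla P-x),\qquad \dv u=0
\end{equation}
are a standard model of large scale flow in the atmosphere and the ocean \cite{Cu}. Here $x\in\R^d$, with $Jx=(-x_2,x_1)$ if $d=2$ and $Jx=(-x_2,x_1,0)$ if $d=3$. The function $p=P-\frac12|x|^2$ is the deviation of the pressure from a state of rest, and $J\nabla p$ is the geostrophic wind. Following Cullen and Purser \cite{CP}, one requires $P$ to be convex. We settle the question of global regularity for \eqref{eq:sg} in smooth bounded convex domains: in each of them, there are smooth solutions that break down in finite time.

A consequence of \eqref{eq:sg} is that the potential vorticity is transported:
\begin{equation}\label{eq:pv}
q_t+u\cdot\nabla q=0\quad\mbox{where}\quad q=\det D^2P .
\end{equation}
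The planar system is thus a fully nonlinear analogue of the two-dimensional Euler equations, whose smooth solutions are global both in bounded domains and on the torus. Whether smooth solutions of \eqref{eq:sg} are global is a well-known problem; see \cite{L2,F2}.

Global weak solutions were constructed by Benamou and Brenier \cite{BB} in dual variables and by Cullen and Feldman \cite{CF} in Lagrangian variables. Ambrosio, Colombo, De Philippis and Figalli obtained Eulerian weak solutions on the torus \cite{ACDF1}, and in convex domains for a class of data with unbounded gradient \cite{ACDF2}. Classical solutions exist for a short time by the work of Loeper \cite{L2} and Cheng, Cullen and Feldman \cite{CCF} on the torus, and of Silini \cite{Si} in bounded planar domains. McCann and Oberman \cite{MO} found exact solutions in an ellipse.

Singularities have long been expected in the presence of a boundary. Hoskins and Bretherton \cite{HB} found fronts in special three-dimensional flows between two infinite planes, driven by an imposed strain or shear of infinite energy. It is also known that a convex potential can be singular when the range of its gradient is not convex \cite{Ca,Cu}. To our knowledge, breakdown of a smooth solution has not previously been proved in a bounded domain, in either dimension.

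Our local theory follows that of T\i\u{g}lay \cite{Ti} for Novikov's equation, and our breakdown argument has a parallel in that paper. There the problem is solved as an ordinary differential equation in Lagrangian variables, an orbit invariant preserves a sign condition, and the sign turns a conserved integral into a pointwise bound. Here the invariant is \eqref{eq:pv}, the sign condition is $D^2P>0$, and the conserved integral is the energy. The resulting pointwise bound leads to the opposite conclusion. It forces each particle on the wall to keep nearly its initial wind speed, so that a fast particle must catch up with a slow one.

Section 2 contains local well-posedness, a persistence result and a criterion for breakdown in the plane. The first is proved by the method of Ebin and Marsden \cite{EM}, applied to Brenier's polar factorization \cite{Br}; the linearization of this factorization was studied by Loeper \cite{L1}. The second uses a rescaling argument of the kind found in \cite{Sim}. The criterion compares pointwise values with a conserved $L^2$ norm, as does that of Castro, C\'ordoba and Gancedo \cite{CCG} for the Burgers--Hilbert equation.

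Section 3 treats dimensions two and three together. There we show that the singularity cannot be avoided by passing to weak solutions: for suitable smooth data all of them acquire a front.

Our mechanism needs a wall, so it does not decide the periodic problem. The initial pressures in our examples can be arbitrarily small in $C^1$, but we do not obtain smallness in $C^2$.

\section{Local well-posedness and breakdown of smooth solutions}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded convex domain with $C^\infty$ boundary and outer normal $\nu$. We supplement \eqref{eq:sg} with
\begin{equation}\label{eq:data}
u\cdot\nu=0\ \mbox{ on }\partial\Omega,\qquad P(0,\cdot)=P_0=\tfrac12|x|^2+p_0,\qquad D^2P_0>0\ \mbox{ on }\ov .
\end{equation}
Fix $\alpha\in(0,1)$. A \emph{classical solution} on $[0,T)$ is one for which
\[
\nabla P,\ u\in C^1([0,T)\times\ov)\cap L^\infty_{\rm loc}([0,T),C^{1,\alpha}(\ov)).
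\]
We identify potentials that differ by a function of time.

We first collect notation and standard facts. The norms of $C^k$ and $C^{k,\alpha}$ are $\|\cdot\|_k$ and $\|\cdot\|_{k,\alpha}$, the H\"older seminorm is $[\,\cdot\,]_\alpha$, and $(Dw)_{ij}=\partial_jw_i$. We write $\pi(y)$ for the point of $\ov$ nearest to $y$, and $f(y)=|y-\pi(y)|=\dist(y,\Omega)$.

The signed distance to $\partial\Omega$, negative in $\Omega$, is convex. Fix $r_0>0$ so that normal coordinates are valid up to depth $3r_0$ and the curvatures of $\partial\Omega$ are at most $1/(2r_0)$. Composing the signed distance with a convex nondecreasing function, we obtain a smooth convex function $\varrho$ on $\R^d$ with $|\nabla\varrho|\le1$. It is negative in $\Omega$ and equals the signed distance wherever the latter exceeds $-r_0$.

For $m\ge0$, $k\ge1$ and a diffeomorphism $\eta$ of $\ov$ one has
\begin{gather}
\|gh\|_{m,\alpha}\le C(\|g\|_0\|h\|_{m,\alpha}+\|g\|_{m,\alpha}\|h\|_0),\label{eq:prod}\\
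\|g\circ\eta^{\pm1}\|_{k,\alpha}\le C(\|g\|_{k,\alpha}+\|g\|_1\|\eta\|_{k,\alpha}),\label{eq:comp}
\end{gather}
where the constant in \eqref{eq:comp} depends on $\|\eta^{\pm1}\|_1$; see \cite[Chapter 16]{CDK}.

For a field $H$ of symmetric matrices and a vector field $w$ set
\[
L_Hw=\big(\dv w,\ H\,Dw-(Dw)^TH,\ w\cdot\nu|_{\partial\Omega}\big).
\]
Let $\|\cdot\|_{(k)}$ be the norm of $C^{k-1,\alpha}(\ov)\times C^{k-1,\alpha}(\ov)\times C^{k,\alpha}(\partial\Omega)$. Let $\mathcal Y^k$ be the closed subspace of triples $(g,\omega,h)$ in which $\omega$ is antisymmetric and, as a $2$-form, closed in the sense of distributions. By the classical theory of the div--curl system \cite[Chapters 7 and 8]{CDK}, $L_I$ is an isomorphism from $C^{k,\alpha}$ onto the set of triples in $\mathcal Y^k$ with $\int_\Omega g=\int_{\partial\Omega}h$.

Finally, by the theorem of J\"orgens, Calabi and Pogorelov, a convex solution of $\det D^2\psi=\mathrm{const}>0$ on $\R^d$ is a quadratic polynomial; see \cite{F1}.

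\begin{theorem}[Local well-posedness]\label{th:lwp}
For $P_0\in C^{2,\alpha}(\ov)$ the problem \eqref{eq:sg}, \eqref{eq:data} has a unique maximal classical solution, defined on an interval $[0,T)$ with $T>0$. It satisfies $D^2P>0$. If $P_0\in C^\infty(\ov)$, then $\nabla P$ and $u$ belong to $C^\infty([0,T)\times\ov)$.
\end{theorem}

We begin with the Lagrangian form of the problem. Given a classical solution, let $\eta$ be the flow of $u$ and let $\zeta=\nabla P\circ\eta$. Each $\eta(t)$ is a volume preserving diffeomorphism of $\ov$, and
\begin{equation}\label{eq:lag}
\dot\zeta=J(\zeta-\eta),\qquad \zeta(0)=\nabla P_0 .
\end{equation}
Put $H=D^2P$, so that $D\zeta=(H\circ\eta)D\eta$. As long as $H$ is invertible,
\begin{equation}\label{eq:dzeta}
\partial_tD\zeta=J(I-H^{-1}\circ\eta)\,D\zeta .
\end{equation}
The product of an antisymmetric and a symmetric matrix has trace zero. Hence $\det D\zeta$ does not depend on time, and we obtain the orbit invariant
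\begin{equation}\label{eq:orbit}
(\det D^2P)\circ\eta=\det D^2P_0 .
\end{equation}
No eigenvalue of $H$ can therefore reach zero. The sign condition $D^2P>0$ holds for as long as the classical solution exists.

To close \eqref{eq:lag} we express $\eta$ through $\zeta$. For $k\ge1$ let $\mathcal U^k\subset C^{k,\alpha}(\ov,\R^d)$ consist of all maps $\nabla P\circ\eta$, where $P\in C^{k+1,\alpha}(\ov)$, $D^2P>0$, and $\eta$ is a volume preserving $C^{k,\alpha}$ diffeomorphism of $\ov$. If $\zeta=\nabla P\circ\eta$ and $\xi:\Omega\to\Omega$ preserves Lebesgue measure, then convexity and $\int P\circ\eta=\int P\circ\xi$ give
\begin{equation}\label{eq:polar}
\int_\Omega\zeta\cdot(\eta-\xi)\ge c\int_\Omega|\eta-\xi|^2
\end{equation}
for some $c>0$. Adding these inequalities for two factorizations of $\zeta$ shows that $\eta$ is determined by $\zeta$. We write $\eta=\Pi(\zeta)$. The smoothness of $\Pi$ will follow from the next lemma.

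\begin{lemma}\label{lem:lin}
Let $k\ge1$ and let $H\in C^{k-1,\alpha}(\ov)$ satisfy $H\ge\Lambda^{-1}I$ and $\|H\|_{0,\alpha}\le\Lambda$. Then, for $w\in C^{k,\alpha}$,
\begin{equation}\label{eq:schauder}
\|w\|_{k,\alpha}\le C\big(\|L_Hw\|_{(k)}+\|H\|_{k-1,\alpha}\|w\|_1\big),
\end{equation}
where $C=C(\Omega,k,\alpha,\Lambda)$. If $H$ is a Hessian, then $(w,m)\mapsto L_Hw-(m,0,0)$ is an isomorphism from $C^{k,\alpha}\times\R$ onto $\mathcal Y^k$.
\end{lemma}

\begin{proof}
For constant $H$, the substitution $\tilde w(y)=H^{1/2}w(H^{-1/2}y)$ reduces $L_H$ to $L_I$ on the domain $H^{1/2}\Omega$. Thus $\|w\|_{k,\alpha}\le C\|L_Hw\|_{(k)}$, uniformly on compact sets of positive matrices.

In general, take a partition of unity $\chi_j$ subordinate to balls $B(x_j,r)$, and apply this estimate to $\chi_jw$ with the matrix $H(x_j)$. By \eqref{eq:prod}, the norm of $L_{H(x_j)}(\chi_jw)-\chi_jL_Hw$ is at most
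\[
Cr^\alpha\|\chi_jw\|_{k,\alpha}+C_r\big(\|w\|_{k-1,\alpha}+\|H\|_{k-1,\alpha}\|w\|_1\big).
\]
We fix $r$ so small that the first term is absorbed, sum over $j$, and remove $\|w\|_{k-1,\alpha}$ by interpolation. This gives \eqref{eq:schauder}.

If $H$ is a Hessian, then $H\,Dw-(Dw)^TH=D(Hw)-D(Hw)^T$ in the sense of distributions, so the operator takes values in $\mathcal Y^k$. Suppose that $(w,m)$ is in its kernel. The divergence theorem gives $m=0$, and $Hw=\nabla g$ for some $g\in C^1(\ov)$. Hence $\int Hw\cdot w=0$ and $w=0$. By \eqref{eq:schauder}, the operators associated with $(1-\tau)I+\tau H$, $0\le\tau\le1$, form a continuous family of semi-Fredholm operators. The index is zero at $\tau=0$, and therefore at $\tau=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lwp}]
We claim that $\mathcal U^k$ is open and that $\Pi:\mathcal U^k\to C^{k,\alpha}$ is smooth. Right translation by a fixed volume preserving $C^{k,\alpha}$ diffeomorphism is a linear automorphism of $C^{k,\alpha}$ that commutes with $\Pi$. So it is enough to work near a point $\zeta=\nabla P$. Consider the smooth map
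\[
F(\eta,m;\zeta)=\big(\det D\eta-m,\ (D\zeta)^TD\eta-(D\eta)^TD\zeta,\ \varrho\circ\eta|_{\partial\Omega}\big).
\]
Its second component is the closed form $\sum_i d\zeta_i\wedge d\eta_i$, so $F$ takes values in $\mathcal Y^k$. It vanishes at $(\mathrm{id},1;\nabla P)$, where its derivative in $(\eta,m)$ is the isomorphism of Lemma \ref{lem:lin}. By the implicit function theorem, $F=0$ has a solution $(\eta,m)$ near $(\mathrm{id},1)$ that depends smoothly on $\zeta$.

This $\eta$ is $C^1$ close to the identity and maps $\partial\Omega$ into itself. It is therefore a diffeomorphism of $\ov$, which forces $m=1$. The matrix $D\zeta(D\eta)^{-1}$ is symmetric and close to $D^2P$, so $\zeta\circ\eta^{-1}$ is the gradient of a function with positive Hessian. This proves the claim.

The Cauchy problem now becomes the ordinary differential equation
\begin{equation}\label{eq:ode}
\dot\zeta=J(\zeta-\Pi(\zeta)),\qquad\zeta(0)=\nabla P_0 .
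\end{equation}
Let $[0,T)$ be its maximal interval in $\mathcal U^1$. The formulas $\eta=\Pi(\zeta)$, $u=\dot\eta\circ\eta^{-1}$ and $\nabla P=\zeta\circ\eta^{-1}$ define a classical solution. Conversely, for any classical solution, $\zeta(t)$ lies in $\mathcal U^1$ by \eqref{eq:orbit}. It is locally Lipschitz in $t$ with values in $C^{1,\alpha}$ by \eqref{eq:lag}, and so it solves \eqref{eq:ode}. This gives uniqueness.

Let $P_0$ be smooth, and suppose that the lifespan $T_k$ of \eqref{eq:ode} in $\mathcal U^k$ is less than $T$ for some $k\ge2$. Differentiating \eqref{eq:sg} and taking the antisymmetric part, we find
\[
L_Hu=\big(0,\ J(H-I)+(H-I)J,\ 0\big).
\]
On $[0,T_k]$ the $C^{1,\alpha}$ norms of $\zeta$, $\eta^{\pm1}$ and $u$ are bounded, and $H$ is uniformly positive. Put $N=1+\|\eta\|_{k,\alpha}+\|\zeta\|_{k,\alpha}$. Then \eqref{eq:comp} and \eqref{eq:schauder} give, in turn,
\[
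\|H\|_{k-1,\alpha}\le CN,\qquad \|u\|_{k,\alpha}\le CN,\qquad \|\dot\eta\|_{k,\alpha}+\|\dot\zeta\|_{k,\alpha}\le CN .
\]
By Gronwall's inequality $\eta$ and $\zeta$ converge in $C^{k,\alpha}$ as $t\to T_k$. Thus $\zeta(T_k)\in\mathcal U^k$, contrary to the definition of $T_k$.
\end{proof}

The next result identifies the quantity that must blow up when $T$ is finite. It plays the role that the criterion of Beale, Kato and Majda \cite{BKM} plays for the Euler equations.

\begin{proposition}[Persistence of solutions]\label{prop:pers}
If $T<\infty$, then
\[
\limsup_{t\to T}\|D^2P(t)\|_0=\infty .
\]
\end{proposition}

\begin{proof}
We show below that if $\zeta\in\mathcal U^1$ and $\eta=\Pi(\zeta)$, and if the matrices $D\zeta$, $D\eta$ and their inverses are bounded by $\Lambda$, then
\begin{equation}\label{eq:goal}
[D\eta]_\alpha\le C(\Omega,\alpha,\Lambda)\,(1+[D\zeta]_\alpha).
\end{equation}
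Granting this, suppose that $T<\infty$ and that $H$ is bounded on $[0,T)$. Then $H^{-1}$ is bounded by \eqref{eq:orbit}, and $(D\zeta)^{\pm1}$ and $(D\eta)^{\pm1}$ are bounded by \eqref{eq:dzeta}. By \eqref{eq:lag}, \eqref{eq:goal} and Gronwall's inequality, $\zeta$, $\dot\zeta$ and $\eta$ are bounded in $C^{1,\alpha}$. Hence $\zeta$ has a limit in $C^{1,\alpha}$ as $t\to T$. Along a subsequence, $\eta$ converges in $C^1$ to a volume preserving $C^{1,\alpha}$ diffeomorphism, and the limit of $D\zeta(D\eta)^{-1}$ is symmetric and positive. So the limit of $\zeta$ lies in $\mathcal U^1$, which contradicts maximality.

\emph{Rescaling.} If \eqref{eq:goal} fails, there are pairs $\zeta_n,\eta_n$ with $[D\eta_n]_\alpha=r_n^{-\alpha}$, $r_n\to0$ and $r_n^\alpha[D\zeta_n]_\alpha\to0$. Choose $a_n\ne b_n$ with
\begin{equation}\label{eq:points}
|D\eta_n(a_n)-D\eta_n(b_n)|\ge\tfrac12r_n^{-\alpha}|a_n-b_n|^\alpha .
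\end{equation}
Then $|a_n-b_n|\le Rr_n$ with $R=(4\Lambda)^{1/\alpha}$. On $\Omega_n=(\Omega-a_n)/r_n$ define
\[
\tilde\eta_n(x)=r_n^{-1}\big(\eta_n(a_n+r_nx)-\eta_n(a_n)\big),
\]
and define $\tilde\zeta_n$ in the same way. In what follows convergence is on bounded sets and along a subsequence.

The domains $\Omega_n$ converge smoothly to $\Sigma$, which is either $\R^d$ or a half-space. The matrices $D\tilde\zeta_n$ converge in $C^{0,\alpha}$ to a constant invertible matrix $A$. The maps $\tilde\eta_n$ are bounded in $C^{1,\alpha}$ and converge in $C^1$ to some $\tilde\eta$. Since $A^TD\tilde\eta$ is symmetric and uniformly positive, we have
\[
A^T\tilde\eta=\nabla\psi,\qquad D^2\psi>0,\qquad\det D^2\psi=\det A\quad\mbox{on }\overline\Sigma .
\]

Suppose that $\Sigma$ is a half-space. Then $\eta_n(a_n)$ is within $O(r_n)$ of $\partial\Omega$, and the functions $r_n^{-1}\varrho(\eta_n(a_n)+r_ny)$ converge smoothly to an affine function $c+e\cdot y$ with $|e|=1$. Because $\varrho\circ\eta_n=0$ on $\partial\Omega$,
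\begin{equation}\label{eq:bdry}
c+e\cdot\tilde\eta_n\to0\quad\mbox{in }C^{1,\alpha}(\partial\Omega_n).
\end{equation}
In the limit, $\beta\cdot\nabla\psi=-c$ on $\partial\Sigma$, where $\beta=A^{-1}e$. The vector $\beta$ is transversal to $\partial\Sigma$, since $\partial_\beta^2\psi>0$. After an affine change of variables and the subtraction of a linear function, we have $\Sigma=\{x_d>0\}$ and $\partial_d\psi=0$ on $\partial\Sigma$. The even reflection of $\psi$ is then a convex $C^{2,\alpha}$ function on $\R^d$ with constant Hessian determinant.

In both cases $\psi$ is therefore quadratic. In the original variables this means that $\tilde\eta(x)=Bx$, where $\det B=1$ and $G=A^TB$ is symmetric and positive. In the half-space case $c+e\cdot Bx$ vanishes on $\partial\Sigma$, so $B^Te$ is normal to $\partial\Sigma$.

\emph{Linearization.} The fields $v_n=B^{-1}\tilde\eta_n-x$ tend to zero in $C^1$ and are bounded in $C^{1,\alpha}$. The identity $\det(I+Dv_n)=1$ expresses $\dv v_n$ through products of at least two entries of $Dv_n$. Hence $\dv v_n\to0$ in $C^{0,\alpha}$. The symmetry of
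\[
(D\tilde\zeta_n)^TD\tilde\eta_n=G+G\,Dv_n+(D\tilde\zeta_n-A)^TD\tilde\eta_n
\]gives $G\,Dv_n-(Dv_n)^TG\to0$ in $C^{0,\alpha}$. In the half-space case, \eqref{eq:bdry} shows that
\[
B^Te\cdot v_n=(c+e\cdot\tilde\eta_n)-(c+e\cdot Bx)\to0\quad\mbox{in }C^{1,\alpha}(\partial\Omega_n).
\]
The normals of $\partial\Omega_n$ converge smoothly to a multiple of $B^Te$, so the normal component of $v_n$ also tends to zero in $C^{1,\alpha}$.

Let $\chi\in C_c^\infty(\R^d)$ equal $1$ on $B(0,R+1)$, and put $w_n(a)=r_n(\chi v_n)((a-a_n)/r_n)$. We have shown that $\|L_Gw_n\|_{(1)}=o(r_n^{-\alpha})$ and $\|w_n\|_1=o(1)$. Hence $[Dw_n]_\alpha=o(r_n^{-\alpha})$ by \eqref{eq:schauder}. But $Dw_n=B^{-1}D\eta_n-I$ at $a_n$ and $b_n$, which contradicts \eqref{eq:points}.
\end{proof}

We turn to the conservation law. The energy
\[
E=\int_\Omega|\nabla p|^2\,dx=\int_\Omega|\zeta-\eta|^2\,da
\]
is constant along classical solutions, since \eqref{eq:lag} gives $\dot E=-2\int\nabla p\cdot u=0$. The sign condition converts it into a pointwise estimate. Bounds of this type for monotone maps are familiar in optimal transport; see \cite{BJR}. The version we need holds up to the boundary, and it controls the nearest point projection of the gradient.

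\begin{lemma}\label{lem:mono}
Let $P$ be convex and Lipschitz on $\ov$, and let $E=\int_\Omega|\nabla P(z)-z|^2dz$. If $y$ is a subgradient of $P$ at $x\in\ov$, then
\[
|x-\pi(y)|^{2d+2}\le C(\Omega)\,(1+f(y))^d\,E .
\]
\end{lemma}

\begin{proof}
Let $h=|x-\pi(y)|$, which we may assume positive. Put $z_0=(x+\pi(y))/2$ and $g(z)=(y-z)\cdot(x-z)$. Since $(y-\pi(y))\cdot(x-\pi(y))\le0$, we have $g(z_0)\le-h^2/4$. On $\ov$ we have $|\nabla g|\le R:=f(y)+2\diam\Omega$. With $r=h^2/(8R)$, it follows that $g\le-h^2/8$ and $|x-z|\le h$ on $\Omega\cap B(z_0,r)$.

The monotonicity inequality $(y-\nabla P(z))\cdot(x-z)\ge0$ gives
\[
g(z)\ge-|\nabla P(z)-z|\,|x-z| .
\]
So $|\nabla P(z)-z|\ge h/8$ almost everywhere on $\Omega\cap B(z_0,r)$. By convexity of $\Omega$, this set has measure at least $(r/\diam\Omega)^d|\Omega|$.
\end{proof}

For the rest of this section $d=2$, and $\gamma:\R\to\partial\Omega$ is the periodic counterclockwise parametrization by arclength.

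\begin{theorem}[Breakdown]\label{th:break}
For every $M>0$ there is a constant $C_*=C_*(\Omega,M)$ with the following property. Let $P_0\in C^{2,\alpha}(\ov)$ satisfy $D^2P_0>0$, let $|\nabla p_0|\le M$ on $\partial\Omega$, and put $\delta=E^{1/6}$. Suppose that for some $s_1<s_2$, with $\ell=s_2-s_1$,
\begin{equation}\label{eq:crit}
\sigma:=|\nabla p_0(\gamma(s_1))|-|\nabla p_0(\gamma(s_2))|>C_*\sqrt{\delta(\ell+\delta)} .
\end{equation}
Then $T\le C_*(\ell+\delta)/\sigma$, and $D^2P$ is unbounded as $t\to T$.
\end{theorem}

\begin{proof}
Below, $c$, $C$ and the constants implied by $O(\cdot)$ depend only on $\Omega$ and $M$. Put $t_1=K(\ell+\delta)/\sigma$ and suppose that $T>t_1$. We shall choose $K$ first and then $C_*\ge K$. By \eqref{eq:crit},
\begin{equation}\label{eq:small}
\delta\le\sigma/C_*\le M/C_*,\qquad \delta t_1\le K\sigma/C_*^2 .
\end{equation}

For $i=1,2$ let $\eta_i(t)$ and $\zeta_i(t)$ be the values of $\eta$ and $\zeta$ at the label $\gamma(s_i)$. Note that $\eta_i\in\partial\Omega$. As long as $f(\zeta_i)\le2M$, which holds near $t=0$, Lemma \ref{lem:mono} gives $|\eta_i-\pi(\zeta_i)|\le C\delta$. So $\zeta_i$ is either outside $\Omega$ or within $C\delta$ of $\partial\Omega$. For large $C_*$ we can therefore write
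\[
\zeta_i=\gamma(\theta_i)+U_i\,\nu(\gamma(\theta_i)),\qquad U_i\ge-C\delta,\qquad|\eta_i-\gamma(\theta_i)|\le C\delta ,
\]
with $\theta_i$ and $U_i$ of class $C^1$. In particular $U_i(0)=|\nabla p_0(\gamma(s_i))|+O(\delta)$.

Let $\kappa\ge0$ be the curvature of $\gamma$. Since $\gamma'=J\nu$, the normal and tangential components of \eqref{eq:lag} are
\begin{equation}\label{eq:burgers}
\dot U_i=O(\delta),\qquad(1+\kappa(\theta_i)U_i)\,\dot\theta_i=U_i+O(\delta).
\end{equation}
Let $V\in[0,M]$ be the mean of the two speeds in \eqref{eq:crit}. If $C_*$ is large in terms of $K$, then \eqref{eq:small} and \eqref{eq:burgers} give, for $t\le t_1$,
\[
U_2\le V-\tfrac14\sigma,\qquad V+\tfrac14\sigma\le U_1\le M+\tfrac14\sigma<2M .
\]
By continuity, these estimates hold on all of $[0,t_1]$.

Set $\Theta(s)=\int_0^s(1+V\kappa)$. By \eqref{eq:burgers},
\[
\frac d{dt}\Theta(\theta_i)=V+\frac{U_i-V}{1+\kappa(\theta_i)U_i}+O(\delta),
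\]
and the denominators lie in $[\frac12,C]$. Hence, again for large $C_*$,
\begin{equation}\label{eq:catch}
\frac d{dt}\big(\Theta(\theta_1)-\Theta(\theta_2)\big)\ge c\sigma\quad\mbox{on }[0,t_1].
\end{equation}

On the other hand, $\eta(t)$ restricts to a diffeomorphism of the wall. Thus $\eta(t,\gamma(s))=\gamma(S(t,s))$, where $S$ is continuous and increasing in $s$, with $S(0,s)=s$. Choosing the lifts $\theta_i$ suitably, we have $|\theta_i(t)-S(t,s_i)|\le C\delta$ throughout. Therefore
\[
\theta_2(0)-\theta_1(0)\le\ell+C\delta,\qquad\theta_1(t_1)-\theta_2(t_1)\le C\delta .
\]
Integrating \eqref{eq:catch} yields $c\sigma t_1\le C(\ell+\delta)$, that is, $K\le C/c$. Any larger choice of $K$ gives a contradiction. The last assertion follows from Proposition \ref{prop:pers}.
\end{proof}

Any two points of the wall can be written as $\gamma(s_1)$ and $\gamma(s_2)$ with $\ell\le|\partial\Omega|$. So the solution breaks down as soon as
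\begin{equation}\label{eq:osc}
\max_{\partial\Omega}|\nabla p_0|-\min_{\partial\Omega}|\nabla p_0|>C(\Omega,M)\,E^{1/12}.
\end{equation}
This inequality is stable under $C^1$ perturbations of $p_0$. For an example in the unit disc, take the entire convex function
\[
p_0(x)=\eps\exp\Big(x_1+\frac{|x|^2-1}{2\eps}\Big).
\]
Its energy is $O(\eps)$, and the wind speeds at $(1,0)$ and $(-1,0)$ are $(1+\eps)e$ and $(1-\eps)/e$. Thus \eqref{eq:osc} holds for all small $\eps$.

In this example the potential vorticity is large near the wall. The next theorem shows that breakdown does not require this.

\begin{theorem}[Constant potential vorticity]\label{th:unif}
Let $\Omega\subset\R^2$ have a boundary of positive curvature. For every $\mu>0$ there is a convex $P_0\in C^\infty(\ov)$ with $\det D^2P_0\equiv1$, $\|p_0\|_0\le\mu$ and $\|\nabla p_0\|_0\le\mu$, for which $T\le\mu$.
\end{theorem}

\begin{remark}
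The data are supplied by the following theorem of Caffarelli, Nirenberg and Spruck \cite{CNS}. In such a domain, for each $\varphi\in C^\infty(\partial\Omega)$, the problem $\det D^2P=1$, $P|_{\partial\Omega}=\varphi$ has a unique convex solution in $C^\infty(\ov)$. The linearized Dirichlet problem is uniquely solvable, so the solution depends continuously on $\varphi$ in the $C^{2,\alpha}$ norms.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:unif}]
We may assume that $\mu<\min(1,r_0)$. Let $\Gamma\subset\partial\Omega$ be an open arc of small length $\ell_0$. For $\eps<\mu$ choose $g\in C_c^\infty(\Gamma)$ with $0\le g\le\eps$ and $\max|g'|>\mu$. Solve the Dirichlet problem with $\varphi=\frac12|x|^2+\tau g$, $0\le\tau\le1$. By continuity in $\tau$, one of these solutions $P_0$ has $\|\nabla p_0\|_0=\mu$.

The comparison principle gives $0\le p_0\le\eps$. Moreover $\Delta p_0\ge2\sqrt{\det D^2P_0}-2=0$. Therefore
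\[
\delta^6=E=\int_{\partial\Omega}p_0\,\partial_\nu p_0-\int_\Omega p_0\,\Delta p_0\le\eps\mu\ell_0 .
\]

At each $b\in\partial\Omega\setminus\Gamma$ the function $p_0$ attains its minimum, so $\nabla p_0(b)=-\lambda\nu(b)$ with $0\le\lambda\le\mu$. Then $\nabla P_0(b)\in\ov$, and Lemma \ref{lem:mono} gives $|\nabla p_0(b)|\le C\delta$.

At a point where $|\nabla p_0|=\mu$, the same lemma gives $f(\nabla P_0)\ge\mu-C\delta$, which is positive for small $\eps$. The map $\nabla P_0$ is open on $\Omega$, and $f$ has no positive local maximum. So $f\circ\nabla P_0$ is maximal at some $a\in\partial\Omega$, and there $|\nabla p_0(a)|\ge\mu-C\delta$. For small $\eps$ this forces $a\in\Gamma$.

We apply Theorem \ref{th:break}, with $M=1$, to $a$ and the counterclockwise endpoint of $\Gamma$. For small $\eps$ we have $\sigma\ge\mu/2$, and \eqref{eq:crit} holds. Hence $T\le2C_*(\ell_0+\delta)/\mu$. It remains to choose first $\ell_0$ and then $\eps$ small.
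\end{proof}

\section{Discontinuity of weak solutions}

We return to $d\in\{2,3\}$ and an arbitrary smooth bounded convex domain, and ask what happens after the classical solution has ceased to exist.

A \emph{Lagrangian solution} consists of convex functions $P(t)$ on $\Omega$ and Borel maps $\eta(t,a)$, $\zeta(t,a)$ with the following properties:
\begin{enumerate}
\item Each $\eta(t):\Omega\to\Omega$ preserves Lebesgue measure, and $\eta(0)=\mathrm{id}$.
\item For each $t$, $\zeta(t)=\nabla P(t)\circ\eta(t)$ almost everywhere.
\item For almost every $a$, the curve $\zeta(\cdot,a)$ is absolutely continuous and solves \eqref{eq:lag}.
\end{enumerate}
This class contains the classical solutions and the global weak solutions of \cite{CF}. We do not need to know whether such solutions are unique. We write $\partial P(t,x)$ for the subdifferential in $x$.

\begin{theorem}[Formation of fronts]\label{th:front}
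Let $t_*>0$ and $\mu>0$. There exist $P_0\in C^\infty(\ov)$, with $D^2P_0\ge\frac12I$ and $\|p_0\|_1<\mu$, and a number $r>0$ with the following property. For every Lagrangian solution with datum $P_0$, and every time $t$ of its existence that is sufficiently close to $t_*$, the set
\[
\mathcal F(t)=\{x\in\Omega:\ \diam\partial P(t,x)\ge2r\}
\]
has positive $(d-1)$-dimensional Hausdorff measure. In particular, the smooth solution has lifespan $T\le t_*$, and $D^2P$ is unbounded as $t\to T$.
\end{theorem}

When the energy is small, Lemma \ref{lem:mono} allows us to replace $\eta$ by $\pi(\zeta)$ in \eqref{eq:lag}. This leads to the vector field
\[
W(y)=J(y-\pi(y))
\]
on $\R^d$, which has Lipschitz constant at most $1$. Its flow $\Phi_t$ fixes $\ov$ and preserves $f$. We shall use this flow to open a gap in the range of $\nabla P$, across which the gradient has to jump.

\begin{proof}[Proof of Theorem \ref{th:front}]
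\emph{The gap.} Fix $x_0\in\partial\Omega$ whose normal $\nu_0$ satisfies $J\nu_0\ne0$. For small $\lambda>0$, define $x_\lambda\in\partial\Omega$ by
\[
\Phi_{-t_*}(x_0+\lambda\nu_0)=x_\lambda+\lambda\nu(x_\lambda).
\]
This piece of orbit stays within $O(\lambda)$ of $x_0$, and along it $W=\lambda J\nu_0+O(\lambda^2)$. Hence $x_\lambda=x_0-t_*\lambda J\nu_0+O(\lambda^2)$.

Fix $\lambda<\mu/3$ with $x_\lambda\ne x_{2\lambda}$. Choose $U\in C^\infty(\ov)$ with $0<U\le2\lambda$, $U(x_\lambda)<\lambda$ and $U(x_{2\lambda})=2\lambda$, and let
\[
K=\ov\cup\{x+s\nu(x):\ x\in\partial\Omega,\ 0\le s\le U(x)\}.
\]
The compact set $\Phi_{t_*}(K)$ contains $x_0+2\lambda\nu_0$ but not $x_0+\lambda\nu_0$. So for some $0<r<\min(\lambda/2,r_0)$ it is disjoint from the compact set
\[
Q=\{y:\ |\pi(y)-x_0|\le2r,\ |f(y)-\lambda|\le r\}.
\]

\emph{The data.} Let $p_0=\eps Ue^{\varrho/\eps}$, and put $\phi=\varrho/\eps+\log U$. By convexity of $\varrho$,
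\[
D^2p_0=p_0\,(\nabla\phi\otimes\nabla\phi+D^2\phi)\ge p_0\,D^2\log U\ge-C\eps I .
\]
Also $\nabla p_0=e^{\varrho/\eps}(U\nabla\varrho+\eps\nabla U)$. Thus $D^2P_0\ge\frac12I$ and $\|p_0\|_1<\mu$ for small $\eps$, and $E\to0$ as $\eps\to0$.

Uniformly for $x\in\partial\Omega$ and $0\le s\le\eps^{-1/2}$, we have
\[
\nabla P_0(x-\eps s\nu(x))=x+e^{-s}U(x)\nu(x)+o(1),
\]
while $\nabla P_0(z)=z+o(1)$ at all deeper points. Hence $\nabla P_0(\ov)\to K$ in the Hausdorff metric.

\emph{The range of the gradient.} Consider any Lagrangian solution for $t\le t_*+1$. By \eqref{eq:lag}, $\zeta$ and $\dot\zeta$ are bounded independently of $\eps$. The functions $P(t)$ are therefore uniformly Lipschitz.

The energy is conserved for these solutions too. Indeed, \eqref{eq:polar} holds with $c=0$, so $E(t)$ is the minimum of $\|\zeta(t)-\xi\|_{L^2}^2$ over all measure preserving $\xi$. Thus $E$ is Lipschitz, and the function
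\[
t'\mapsto\|\zeta(t')-\eta(t)\|_{L^2}^2-E(t')
\]
is minimal at $t'=t$. Differentiating, we get $\dot E=2\int(\zeta-\eta)\cdot J(\zeta-\eta)=0$ for almost every $t$.

Lemma \ref{lem:mono} now provides numbers $\delta_\eps\to0$, independent of the solution, such that
\begin{equation}\label{eq:close}
|z-\pi(y)|\le\delta_\eps\quad\mbox{for all }z\in\Omega,\ y\in\partial P(t,z).
\end{equation}
It follows that $|\dot\zeta-W(\zeta)|\le\delta_\eps$. By Gronwall's inequality,
\[
|\zeta(t,a)-\Phi_t(\nabla P_0(a))|\le e^t\delta_\eps\quad\mbox{for almost every }a .
\]
Let $K(t)$ be the essential range of $\nabla P(t)$, which is also that of $\zeta(t)$. Its Hausdorff distance from $\Phi_{t_*}(K)$ tends to zero as $(\eps,t)\to(0,t_*)$, uniformly over all Lagrangian solutions.

We can therefore fix $\eps$ with $\delta_\eps<r/4$ such that two things hold for all $t$ close to $t_*$. First, $K(t)\cap Q=\emptyset$. Second, $P(t)$ is differentiable at some $z_1\in\Omega$ with $|\nabla P(t,z_1)-x_0-2\lambda\nu_0|<r/2$. By \eqref{eq:close} and the choice of $r$,
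\begin{equation}\label{eq:z1}
|z_1-x_0|<r,\qquad f(\nabla P(t,z_1))>\lambda+r .
\end{equation}

\emph{The jump.} Let $\mathcal G$ be the closure in $\Omega\times\R^d$ of the graph of $\nabla P(t)$. The gradient of a convex function is continuous on the set where it exists, so $\mathcal G\subset\Omega\times K(t)$. Also, $(z,y)\in\mathcal G$ implies $y\in\partial P(t,z)$.

Take any $z_2$ in the ball of radius $r/4$ about $x_0-\frac r2\nu_0$. Its distance from $\partial\Omega$ exceeds $\delta_\eps$. By \eqref{eq:close}, every subgradient $y$ at $z_2$ then has $\pi(y)\in\Omega$, and hence $f(y)=0$.

The segment $[z_1,z_2]$ lies in $\Omega\cap B(x_0,r)$. If $z$ belongs to it and $(z,y)\in\mathcal G$, then $|\pi(y)-x_0|\le2r$ and $y\notin Q$, so that $|f(y)-\lambda|>r$. The segment is thus covered by the two closed sets
\[
S_\pm=\{z\in[z_1,z_2]:\ \pm(f(y)-\lambda)\ge r\mbox{ for some $y$ with }(z,y)\in\mathcal G\}.
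\]
We have $z_1\in S_+$ by \eqref{eq:z1}, and $z_2\in S_-$. By connectedness the two sets have a common point. Since $f$ is $1$-Lipschitz, this point belongs to $\mathcal F(t)$.

Finally, $P(t)$ is differentiable at $z_1$, so $\mathcal F(t)$ misses a neighborhood of $z_1$. The map $z\mapsto(z-z_1)/|z-z_1|$ is therefore Lipschitz on $\mathcal F(t)$. Letting $z_2$ vary, we see that the image of $\mathcal F(t)$ contains a nonempty open subset of the unit sphere. Hence $\mathcal H^{d-1}(\mathcal F(t))>0$.

A classical solution has $\mathcal F(t)=\emptyset$, so $T\le t_*$. The unboundedness of $D^2P$ follows from Proposition \ref{prop:pers}.
\end{proof}

\end{document}
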